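\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\g}{\gamma}
\newcommand{\tg}{\tilde\gamma}
\newcommand{\vep}{\varepsilon}
\newcommand{\bk}{\backslash}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Thermodynamic expansion with an explicit gap}
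\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the congruence covers attached to a thin subgroup of $\SL_2(\Z)$ have, apart from finitely many exceptions, no resonances in a strip whose width depends only on the critical exponent $\delta$. For $\delta>39/64$, the strip may be taken to be $\Re(s)>\delta/2+39/128+\epsilon$, also for continued fraction semigroups. We disprove the conjecture of Jakobson and Naud that it extends to $\Re(s)>\delta/2+\epsilon$.
\end{abstract}
\maketitle
\tableofcontents

\section{Statements}

In this note, we make the resonance-free strips of \cite{BGS11,OW16,BKM15} depend on the critical exponent alone, we give their width in a large range, and we show that the conjectured width is wrong. For $\Gamma<\SL_2(\Z)$, write $\Gamma(q)$ for the kernel of reduction mod $q$ on $\Gamma$. The \emph{resonances} of $\Gamma(q)$ are the poles of
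$$
(\Delta-s(1-s))^{-1}:C_c^\infty(\Gamma(q)\bk\bH)\to C^\infty(\Gamma(q)\bk\bH),
$$
always counted with multiplicity.

\begin{thm}\label{thm:1}
For each $\delta\in(0,1]$ there is an $\vep=\vep(\delta)>0$ with the following property. Let $\Gamma<\SL_2(\Z)$ be finitely generated and Zariski dense, with critical exponent $\delta$. If $\delta\le1/2$, assume that $\Gamma$ is torsion-free, and hence Schottky. Then there is a $q_0=q_0(\Gamma,\vep)$ such that, for every $q\ge1$, the groups $\Gamma(q)$ and $\Gamma(\gcd(q,q_0))$ have the same resonances in
$$
\Re(s)\ \ge\ \delta-\vep .
$$
If $\delta>39/64$, one may take any $\vep$ for which
\begin{equation}\label{eq:gap}
\delta-\vep\ >\ \frac\delta2+\frac{39}{128}.
\end{equation}
\end{thm}

Taking $q$ coprime to $q_0$ and using the gap \cite{Nau05} for $\Gamma$ itself, one recovers \cite[Theorem 1.1]{BKM15}. There, and in the higher-dimensional results (see \cite{Sar26}), the width is an unspecified function of $\Gamma$. A width depending only on $\delta$ must allow exceptions, since abelian covers have resonances arbitrarily near $\delta$ \cite{JNS20}.

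The best explicit thresholds that we know of are Gamburd's $5/6$, for $\delta>5/6$ and large prime $q$ \cite{Gam02}, and Calder\'on and Magee's $\delta/6+2/3$, for Schottky groups with $\delta>4/5$ and $q$ free of small prime factors \cite{CM23}. See also \cite{Soa23} for a conditional result on Hecke covers. The threshold in \eqref{eq:gap} is smaller than both for every $\delta$, and is at most $103/128$. Under Selberg's eigenvalue conjecture, our proof gives $\delta/2+1/4$ for all $\delta>1/2$.

For $\delta\le39/64$ we do not compute $\vep(\delta)$, and we use the flattening theorem from Zhang's preprint \cite{Zha26}. Nothing else in this note depends on that theorem.

The same threshold holds for the semigroups of \cite[Theorem 1.2]{BKM15} and \cite{MOW19}. Given a finite set $\cA$ of positive integers, let $\Gamma_\cA$ be the semigroup generated by the products $g_ag_b$, where $a,b\in\cA$ and $g_a=\left(\begin{smallmatrix}0&1\\1&a\end{smallmatrix}\right)$. Let $\delta$ be the dimension of its limit set. By a \emph{congruence representation} we mean an irreducible unitary representation $(\rho,V)$ of $\SL_2(\Z)$, taken up to isomorphism, that factors through some $\SL_2(\Z/q)$. The least such $q$ is its \emph{level}. On bounded holomorphic $V$-valued functions on the disc $|z-1|<3/2$, define
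$$
\cL_{s,\rho}f(z)\ =\ \sum_{\g=g_ag_b}\g'(z)^s\rho(\g)^{-1}f(\g z).
$$

\begin{thm}\label{thm:2}
Suppose that $\Gamma_\cA$ has $\delta>39/64$, and let $\sigma>\delta/2+39/128$. For all but finitely many congruence representations $\rho$, the operator $1-\cL_{s,\rho}$ is invertible throughout the half-plane $\Re(s)\ge\sigma$.
\end{thm}

This applies to every alphabet containing $\{1,2,3\}$, since then $\delta>0.7$.

One would like to replace \eqref{eq:gap} by $\delta/2$. Indeed, Jakobson and Naud \cite[Conjecture 1.2]{JN16} conjectured that, for $\Gamma$ Schottky and $\sigma>\delta/2$, the resonances of $\Gamma(q)$ in $\Re(s)\ge\sigma$ are finite in number and independent of $q$. The analogue for random covers holds at bounded height \cite{CMN24}. For congruence covers it fails, already on the real axis.

\begin{thm}\label{thm:3}
There exist a Zariski dense Schottky group $\Gamma<\SL_2(\Z)$ and a $\sigma>\delta/2$ such that, for every sufficiently large prime $p\equiv1\pmod 8$, the group $\Gamma(p)$ has a real resonance $s\ge\sigma$ of multiplicity at least $(p+1)/2$.
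\end{thm}

We do not determine the optimal threshold. Theorem \ref{thm:3} also says nothing about the essential spectral gap of a single surface.

\section{Proofs}

The arguments of \cite{Gam02,BKM15,CM23} play the large dimension of $\rho$ against a trace, following \cite{SX91}. For \eqref{eq:gap} we instead square the matrix coefficients of $\rho$, a device familiar from \cite{CHH88}. By positivity we may then sum over the whole modular group, where $\rho\otimes\bar\rho$ is controlled by automorphic forms.

Write $\Lambda=\SL_2(\Z)$, $N=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. We use the Frobenius norm, so that $\|\g\|^2=2\cosh d(i,\g i)$, and put $\Gamma_T=\{\g\in\Gamma:\|\g\|\le T\}$. For the groups and semigroups above,
\begin{equation}\label{eq:count}
|\Gamma_T|\ \asymp\ T^{2\delta}\qquad(T\to\infty),
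\end{equation}
see \cite{Rob03,Hen89}. By Kim and Sarnak \cite{KS03}, the spectrum of $\Delta$ on functions of mean zero in $L^2(\Lambda(q)\bk\bH)$ lies in $[1/4-\theta^2,\infty)$, where $\theta=7/64$.

Our substitute for \cite[Theorem 2.1]{BKM15} is a large sieve inequality.

\begin{thm}\label{thm:main}
For every congruence representation $(\rho,V)$, all unit vectors $v,v'\in V$, and all $T\ge1$, we have
\begin{equation}\label{eq:main}
\sum_{\g\in\Lambda_T}|\ip{\rho(\g)v}{v'}|^2\ \ll\ \frac{T^2}{\dim\rho}+T^{1+2\theta},
\end{equation}
with an absolute implied constant.
\end{thm}

This is sharp up to the factor $T^{2\theta}$; see Remark \ref{rmk:sharp}.

For a unitary representation $\xi$ of $\Gamma$, let $L^2(\Gamma\bk\bH,\xi)$ consist of the $F$ with $F(\g z)=\xi(\g)F(z)$ and $\|F\|\in L^2(\Gamma\bk\bH)$. Let $K_RF(z)$ be the integral of $F$ over the ball of radius $R\ge1$ about $z$. Then $K_R$ is a function of $\Delta$, with value $h_R(s)$ at $s(1-s)$. For fixed $\sigma\in(1/2,1]$, the standard bounds on spherical functions give
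\begin{equation}\label{eq:h}
\begin{aligned}
|h_R(s)|&\ll e^{\sigma R}&&\text{if }s(1-s)\ge\sigma(1-\sigma),\\
h_R(s)&\gg e^{\sigma R}&&\text{if }\sigma\le s\le1.
\end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a small disc $U$ inside a fundamental domain for $\Lambda$. Let $\xi$ be a unitary representation of $\Lambda/\{\pm I\}$. To a vector $X$ attach
$$
\Phi_X(z)\ =\ \sum_{\g\in\Lambda/\{\pm I\}}\mathbf 1_U(\g^{-1}z)\,\xi(\g)X ,
$$
so that $\|\Phi_X\|\asymp\|X\|$ in $L^2(\Lambda\bk\bH,\xi)$. Unfolding gives
$$
\ip{K_R\Phi_X}{\Phi_Y}=\sum_\g\ip{\xi(\g)X}{Y}\operatorname{vol}\{(z,z')\in U\times\g U:d(z,z')\le R\}.
$$
If all the coefficients $\ip{\xi(\g)X}{Y}$ are non-negative, it follows that
\begin{equation}\label{eq:compare}
\sum_{\g\in\Lambda_T}\ip{\xi(\g)X}{Y}\ \ll\ \ip{K_R\Phi_X}{\Phi_Y}
\qquad\text{for some }R=2\log T+O(1).
\end{equation}

Take $\xi=\rho\otimes\bar\rho$, $X=v\otimes\bar v$ and $Y=v'\otimes\bar v'$, so that $\ip{\xi(\g)X}{Y}=|\ip{\rho(\g)v}{v'}|^2$. By Schur's lemma, $\xi=\mathbf 1\oplus\xi_0$, where $\xi_0$ has no invariant vector. The components of $X$ and $Y$ along $\mathbf 1$ have norm $(\dim\rho)^{-1/2}$, so they contribute $O(e^R/\dim\rho)$ to the right side of \eqref{eq:compare}.

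If $F\in L^2(\Lambda\bk\bH,\xi_0)$ and $q$ is the level of $\rho$, then the integral of $F$ over $\Lambda(q)\bk\bH$ is an invariant vector, and so vanishes. Thus the Kim--Sarnak bound applies to the coordinates of $F$. By \eqref{eq:h}, the norm of $K_R$ on this space is $O(e^{(1/2+\theta)R})$.
\end{proof}

We also need the familiar bound on dimensions.

\begin{lem}\label{lem:dim}
If $\rho$ has sufficiently large level $q$, then $\dim\rho\ge q^{3/4}$.
\end{lem}
\begin{proof}
The conjugates of $N^{p^{n-1}}$ generate the kernel of the map $\SL_2(\Z/p^n)\to\SL_2(\Z/p^{n-1})$. Factoring $\rho$ over the primes dividing $q$, we see that $\rho(N)$ has an eigenvalue of order exactly $q$. As $N$ is conjugate mod $q$ to $N^{a^2}$ for each unit $a$, the dimension is at least the number of squares in $(\Z/q)^\times$, which is $q^{1-o(1)}$.
\end{proof}

Call $\beta\ge0$ \emph{admissible} for $\Gamma$ if there is a $C$ such that, for each fixed $T\ge1$, all but finitely many congruence representations $\rho$ satisfy
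\begin{equation}\label{eq:adm}
\Big\|\sum_{\g\in\Gamma_T}c_\g\,\rho(\g)\Big\|\ \le\ C\,T^{2\beta}\max|c_\g|
\qquad\text{for all }c_\g\in\bC.
\end{equation}

\begin{cor}\label{cor:adm}
The exponent $\beta=\delta/2+1/4+\theta/2=\delta/2+39/128$ is admissible, both for groups and for semigroups.
\end{cor}
\begin{proof}
By Lemma \ref{lem:dim}, all but finitely many $\rho$ have $\dim\rho\ge T$. Now apply Cauchy--Schwarz, \eqref{eq:count} and \eqref{eq:main}.
\end{proof}

\subsection{Small Critical Exponents}

Corollary \ref{cor:adm} is empty for $\delta\le39/64$. In that range we run the method of Bourgain and Gamburd \cite{BG08}, with steps drawn from a large ball. We use the following case of \cite[Theorem 2.4]{Zha26}, which for square-free $q$ is due to \cite{BGS10}.

\begin{thm}[Zhang]\label{thm:Z}
For each $\kappa>0$ there are $\omega,\eta>0$ such that the following holds for large $q$. Let $\mu$ be a probability measure on $\SL_2(\Z/q)$ with $\|\mu\|_2>q^{-11/8}$. Suppose that
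\begin{equation}\label{eq:NC}
\mu\{x:\tr(gx)\equiv t\ (\operatorname{mod}q_1)\}\ <\ q_1^{-\kappa}
\end{equation}
for all $q_1\mid q$ with $q_1>q^\omega$, all $t$, and all matrices $g$ that are nonzero modulo each prime dividing $q$. Then $\|\mu*\mu\|_2<q^{-\eta}\|\mu\|_2$.
\end{thm}

\begin{prop}\label{prop:flat}
There is a $c(\delta)>0$ such that $\delta-c(\delta)$ is admissible for every $\Gamma$ as in Theorem \ref{thm:1}.
\end{prop}
\begin{proof}
We may assume that $T$ is large in terms of $\Gamma$. Let $\mu$ be the uniform probability measure on the symmetric set $\Gamma_T$, and let $\reg$ be the regular representation of $\Lambda/\{\pm I\}$. We claim that
$$
\|\reg(\mu)\|\ \le\ T^{-c_0},\qquad c_0=c_0(\delta)>0.
$$
For $\delta>1/2$, apply \eqref{eq:compare} to non-negative vectors of $\reg$. The spectrum of $L^2(\bH)$ starts at $1/4$, so $\|\reg(\mu)\|\ll_\epsilon T^{1+\epsilon-2\delta}$. For $\delta\le1/2$, the elements of $\Gamma_T$ have word length $O(\log T)$ in the free group $\Gamma$, and Haagerup's inequality \cite{Haa79} gives $\|\reg(\mu)\|\ll(\log T)^{3/2}T^{-\delta}$. This proves the claim. By weak containment, $\mu^{*n}$ therefore gives mass at most $T^{-c_0n}$ to each amenable subgroup of $\Lambda$.

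Let $m_r(n)$ be the supremum of $\mu^{*n}(H)$ over affine subspaces $H$ of dimension at most $r\le3$ in the space of real $2\times2$ matrices, and put $m_{-1}=0$. If $H$ contains some $x\in\Lambda$, then the group $\{g\in\Lambda:gH=H\}$ lies in $Hx^{-1}$. So it is not Zariski dense, and hence is amenable. For independent $g,g'$ of law $\mu^{*n}$, Cauchy--Schwarz gives
$$
\mu^{*(n+n')}(H)^2\ \le\ \mathbb E\,\mu^{*n'}(g^{-1}H\cap g'^{-1}H)\ \le\ m_{r-1}(n')+T^{-c_0n}.
$$
Four applications yield $m_3(4n)\ll T^{-c_0n/16}$.

Given a large $q_1$, take $n$ maximal with $16T^{16n}<q_1$. Suppose that $x_0,\dots,x_4$ lie in the support of $\mu^{*4n}$ and satisfy the congruence in \eqref{eq:NC}. The $4\times4$ determinant formed by the $x_j-x_0$ is divisible by $q_1$ and has size at most $(2T^{4n})^4$, so it vanishes. Hence all such $x$ lie in one real affine hyperplane, and their mass is $O_T(q_1^{-c_0/256})$. This bound persists under further convolution.

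Now let $\rho$ have large level $q$, and put $n_0=\lceil\log q/\log T\rceil$. We have shown that $\mu^{*n}$ satisfies \eqref{eq:NC} for all $n\ge n_0$, with $\kappa=c_0/300$. Theorem \ref{thm:Z} then gives $\|\mu^{*n}\|_2\le q^{-11/8}$ on $\SL_2(\Z/q)$ for all $n\ge M:=2^jn_0$, where $j=\lceil2/\eta\rceil$ depends only on $\delta$. If $|\nu|\le\mu$, then Plancherel's formula, applied to $(\nu^**\nu)^{*M}$, gives
$$
\dim\rho\cdot\|\rho(\nu)\|^{4M}\ \le\ q^3\|\mu^{*2M}\|_2^2\ \le\ q^{1/4}.
$$
By Lemma \ref{lem:dim}, $\|\rho(\nu)\|\le q^{-1/(8M)}\le T^{-2^{-j-4}}$. Together with \eqref{eq:count}, this is the assertion.
\end{proof}

\subsection{From Expansion to Resonances}\label{sec:res}

Implied constants may now depend on $\Gamma$ and $\sigma$, but not on $\rho$. We start with eigenvalues.

\begin{prop}\label{prop:L2}
Let $\beta$ be admissible for the group $\Gamma$, and let $\sigma>\max(\beta,1/2)$. Then only finitely many $\rho$ admit an eigenfunction in $L^2(\Gamma\bk\bH,\rho)$ with eigenvalue $s(1-s)$, $s\in[\sigma,1]$.
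\end{prop}
\begin{proof}
Increasing $\beta$, we may assume that $1/2<\beta<\sigma$. Let $F$ be such an eigenfunction, of norm $1$. We first prove a version of Gamburd's collar lemma \cite{Gam02}. Choose smooth $\chi_0,\chi_1$ on $\Gamma\bk\bH$ with $\chi_0^2+\chi_1^2=1$, where $\chi_0$ has compact support $\Omega$ and $\chi_1$ is supported in the cusps and funnels. The Dirichlet spectrum of these ends lies in $[1/4,\infty)$, and taking pointwise norms does not increase gradients. Hence
$$
\tfrac14\|\chi_1F\|^2\ \le\ \sum_j\|\nabla(\chi_jF)\|^2\ =\ s(1-s)+\sum_j\big\||\nabla\chi_j|F\big\|^2 .
$$
As $s(1-s)\le\sigma(1-\sigma)<1/4$, the function $\varphi=\mathbf 1_\Omega F$ has norm $\gg1$. By \eqref{eq:h},
$$
\|K_R\varphi\|\ \ge\ \ip{K_R\varphi}{F}\ =\ h_R(s)\|\varphi\|^2\ \gg\ e^{\sigma R}.
$$

The kernel $k(z,z')$ of $K_R^2$ is the area of the intersection of two balls. It is $O(e^{R-d(z,z')/2})$, and vanishes for $d(z,z')>2R$. For $z,z'$ in a bounded lift of $\Omega$, we thus have $k(z,\g z')\ll e^R/\|\g\|$, with support in $\|\g\|\ll e^R$. Unfold and apply \eqref{eq:adm} on dyadic ranges of $\|\g\|$. For all $\rho$ outside a finite set depending on $R$, we get
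$$
\|K_R\varphi\|^2\ \ll\ \sup_{z,z'}\Big\|\sum_{\g\in\Gamma}k(z,\g z')\rho(\g)\Big\|
\ \ll\sum_{T=2^j\ll e^R}e^RT^{2\beta-1}\ \ll\ e^{2\beta R}.
$$
For $R$ large, the two bounds are incompatible.
\end{proof}

Next let $\Gamma$ be Schottky. After a conjugation in $\SL_2(\R)$, which changes norms by a bounded factor, there are discs $D_a$ with real centres and disjoint closures, and generators $\g_a=\g_{\bar a}^{-1}$ mapping the exterior of $D_{\bar a}$ onto $D_a$. Put $D=\bigcup D_a$ and $I_a=D_a\cap\R$. The transfer operator acts on the $V$-valued Bergman space of $D$ by
$$
\cL_{s,\rho}f(z)\ =\ \sum_{a\ne\bar b}\g_a'(z)^s\rho(\g_a)^{-1}f(\g_az),\qquad z\in D_b .
$$
By \cite[Theorem 10.1]{Bor16} and \cite[\S4]{MN20}, the resonances of $\Gamma(q)$ in $\Re(s)>0$ are the zeros of
\begin{equation}\label{eq:zeta}
\prod_\xi\det(1-\cL_{s,\xi})^{\dim\xi},
\end{equation}
where $\xi$ runs over the irreducible representations of $\Gamma/\Gamma(q)$.

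Suppose that $\cL_{s,\rho}f=f\ne0$. Then $f$ is holomorphic near $\overline D$. Following \cite{BD17}, we iterate this equation and stop each branch $\g$ as soon as $\sup_{D_b}|\g'|\le\tau$, for a small $\tau>0$. This gives
\begin{equation}\label{eq:iter}
f(z)\ =\ \sum_{\g\in Z_b(\tau)}\g'(z)^s\rho(\g)^{-1}f(\g z),\qquad z\in D_b.
\end{equation}
Let $\fm$ be the Patterson--Sullivan measure and $x_\g=\g^{-1}\infty$. The distortion estimates of \cite[\S2]{BD17} and \cite[\S3]{MN20} give the following for $\g\in Z_b(\tau)$.
\begin{enumerate}
\item[(a)] We have $\|\g\|\asymp\tau^{-1/2}$, so $|Z_b(\tau)|\ll\tau^{-\delta}$. On $D_b$ we have $|\g'|\asymp\tau$, while $\arg\g'$ and $\g''/\g'$ are bounded. The distances from $\g D_b$ to $\partial D$, and from $x_\g$ to $D_b$, are $\asymp1$.
\item[(b)] The intervals $\g I_b$ have bounded overlap, and $\fm(\g I_b)\asymp\tau^\delta$.
\item[(c)] An interval of length $r\ge\tau$ contains $x_\g$ for $O((r/\tau)^\delta)$ of the $\g$.
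\end{enumerate}
Letting $\tau\to0$ in \eqref{eq:iter} shows that $\Re(s)\le\delta$.

\begin{lem}\label{lem:low}
Let $\beta$ be admissible, $\sigma>\beta$ and $H>0$. Only finitely many $\rho$ admit such an $f$ with $\Re(s)\ge\sigma$ and $|\Im(s)|\le H$.
\end{lem}
\begin{proof}
Inserting Cauchy's formula into \eqref{eq:iter} gives
$$
f(z)\ =\ \frac1{2\pi i}\int_{\partial D}\bigg(\sum_{\g\in Z_b(\tau)}\frac{\g'(z)^s}{\zeta-\g z}\,\rho(\g)^{-1}\bigg)f(\zeta)\,d\zeta .
$$
By (a) and the adjoint of \eqref{eq:adm}, we get $\sup\|f\|\ll_H\tau^{\sigma-\beta}\sup\|f\|$ for all $\rho$ outside a finite set depending on $\tau$. Now fix $\tau$ small.
\end{proof}

At large height we follow Magee and Naud \cite{MN20}, keeping track of the exponent. The input is the theorem of Bourgain and Dyatlov \cite[Theorem 2]{BD17}. It gives an $\vep_1>0$, depending only on $\delta$, such that
\begin{equation}\label{eq:BD}
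\int_{I_b}e^{iy\psi}g\,d\fm\ \ll_{C}\ |y|^{-\vep_1}\qquad(|y|\ge1),
\end{equation}
whenever $\psi$ is real, $\|\psi\|_{C^2}+\|g\|_{C^1}\le C$ and $|\psi'|\ge1/C$ on $I_b$.

\begin{lem}\label{lem:high}
Let $c=\min(\delta,\vep_1)/2$ and $\delta-c/8<\sigma<\delta$. If $\cL_{s,\rho}f=f\neq0$ and $\Re(s)\ge\sigma$, then $|\Im(s)|\ll1$.
\end{lem}
\begin{proof}
Let $t=\Im(s)$ be large in absolute value. Restrict $f$ to $\bigcup I_b$ and normalize so that $\|f\|_\infty=1$. Differentiating \eqref{eq:iter} gives
$$
\|f'\|_\infty\ \ll\ |t|\tau^{\sigma-\delta}+\tau^{1+\sigma-\delta}\|f'\|_\infty .
$$
Taking $\tau$ to be a small constant, we find that $\|f'\|_\infty\ll|t|$.

Now take $\tau=t^{-2}$, so that $f$ varies by $O(1/|t|)$ on each $\g I_b$. On $I_b$ we then have
$$
f\ =\ \sum_{\g\in Z_b(\tau)}(\g')^sv_\g+O(\tau^{\sigma-\delta}/|t|),
$$
with constant vectors $v_\g$ of norm at most $1$. Expand the square of this sum and integrate against $\fm$. By (c), the pairs with $|x_\g-x_{\tg}|\le|t|^{-1/2}$ number $O(\tau^{-2\delta}|t|^{-\delta/2})$. For any other pair, the phase is, up to a constant,
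$$
2t(x_\g-x_{\tg})\psi(x),\qquad\text{where}\quad\psi'(x)=\frac{-1}{(x-x_\g)(x-x_{\tg})}.
$$
By \eqref{eq:BD}, such a pair contributes $O(\tau^{2\sigma}|t|^{-\vep_1/2})$. Therefore $\int\|f\|^2d\fm\ll\tau^{2(\sigma-\delta)}|t|^{-c}$. Using \eqref{eq:iter} once more, with (b), we obtain
$$
1\ \ll\ \tau^{\sigma-\delta}\Big(\int\|f\|\,d\fm+\frac1{|t|}\Big)\ \ll\ |t|^{4(\delta-\sigma)-c/2}.
$$
The last exponent is negative, so $t$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Put $\sigma=\delta-\vep$. For $\delta>39/64$, apply Proposition \ref{prop:L2} with the exponent of Corollary \ref{cor:adm}. For $1/2<\delta\le39/64$, apply it with the exponent of Proposition \ref{prop:flat} and $\vep<\min(c(\delta),\delta-1/2)$. For $\delta\le1/2$, apply Proposition \ref{prop:flat} and Lemmas \ref{lem:low} and \ref{lem:high}, with $\vep<\min(c(\delta),\delta/16,\vep_1/16)$. In each case only finitely many $\rho$ carry an eigenfunction, or a fixed vector of $\cL_{s,\rho}$, with $\Re(s)\ge\sigma$. Let $q_0$ be a common multiple of their levels.

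The resonances of $\Gamma(q)$ in $\Re(s)\ge\sigma$ split according to the irreducible representations $\xi$ of $\Gamma/\Gamma(q)$. This follows from the decomposition of $L^2(\Gamma(q)\bk\bH)$ in the first two cases, and from \eqref{eq:zeta} in the third. Each $\xi$ occurs in the restriction of some $\rho$ of level dividing $q$. If $\xi$ contributes a resonance, then this level also divides $q_0$, so $\xi$ factors through $\Gamma/\Gamma(\gcd(q,q_0))$.
\end{proof}

\subsection{Resonances from the Weil Representation}

We turn to Theorem \ref{thm:3}. On theta functions, the transfer operator twisted by the Weil representation looks like a scalar operator at $s+1/4$. A positivity lemma will turn this resemblance into a true resonance.

Let $p\equiv1\pmod8$ be prime. The even Weil representation $\rho_p$ of $\SL_2(\F_p)$ acts on the space $V$ of even functions on $\F_p$. It is irreducible of dimension $(p+1)/2$ and trivial on $-I$, and
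\begin{align*}
\rho_p(N^2)\phi(n)&=e^{2\pi in^2/p}\phi(n),\\
\rho_p(S)\phi(n)&=p^{-1/2}\sum_me^{-2\pi imn/p}\phi(m);
\end{align*}
see \cite{Ger77}. (The usual root of unity in the second formula is $1$ for these $p$.) For $\Im(z)>0$, define $e_z\in L^2(\R)$ and $\Theta_z\in V$ by
$$
e_z(t)=e^{\pi izt^2},\qquad\Theta_z(n)=p^{-1/4}\sum_{m\equiv n\,(p)}e_z(m/\sqrt p).
$$
By inspection and by Poisson summation, respectively,
\begin{equation}\label{eq:theta}
\rho_p(N^2)\Theta_z=\Theta_{z+2},\qquad\rho_p(S)\Theta_z=(-iz)^{-1/2}\Theta_{-1/z}.
\end{equation}
As $p\to\infty$, Riemann sums give
\begin{equation}\label{eq:lim}
\begin{aligned}
\ip{\Theta_z}{\Theta_{z'}}&\to\ip{e_z}{e_{z'}}=(-i(z-\bar z'))^{-1/2},\\
\ip{\rho_p(S)\Theta_z}{\Theta_{z'}}&\to(1+z\bar z')^{-1/2}.
\end{aligned}
\end{equation}

\begin{rmk}\label{rmk:sharp}
Let $v=\Theta_i/\|\Theta_i\|$. For $\g$ in the index three subgroup $\langle S,N^2\rangle$, these formulas give $|\ip{\rho_p(\g)v}{v}|^2\to2(\|\g\|^2+2)^{-1/2}$. So the second term in \eqref{eq:main} cannot be $o(T)$. Summing over $v'$ in an orthonormal basis shows that the first term is needed too.
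\end{rmk}

Fix a large even integer $w$, and then a much larger integer $k$. Pair the indices $l\in\{1,\dots,2k\}$ by $\bar l=l\pm k$, and set
$$
\g_l=N^{wl}SN^{-w\bar l},\qquad\Gamma=\langle\g_1,\dots,\g_k\rangle .
$$
Then $\g_{\bar l}=-\g_l^{-1}$, and $\Gamma$ is Schottky, with $D_l$ the unit disc about $wl$. At $s=\frac12+\frac6{5w}$, we have
$$
\sum_{l\ne\bar j}\sup_{D_j}|\g_l'|^s\ \le\ 2\sum_{n\ge1}(wn-1)^{-2s},
$$
which tends to $5/6$ as $w\to\infty$. Hence $\delta\le\frac12+\frac6{5w}$, and
$$
\sigma\ :=\ \frac14+\frac2{3w}\ >\ \frac\delta2 .
$$
From now on, $s\in[\sigma,1]$ is real.

We first write $\cL_{s,\rho_p}$ as a product of two self-adjoint operators. Put $g_j(\zeta)=\rho_p(N^{-wj})f(wj+\zeta)$, and abbreviate $d=w(j-l)$. In these coordinates,
$$
(\cL_{s,\rho_p}g)_j(\zeta)=\sum_{l\ne j}((\zeta+d)^2)^{-s}\rho_p(N^{-d}S)\,g_{\bar l}\Big(\frac{-1}{\zeta+d}\Big).
$$
Let $b_n=b_n(s)>0$ be given by $(1-z)^{-2s}=\sum b_n^2z^n$. Identify $(x_n)_{n\ge0}\in\ell^2$ with the function $\sum x_nb_n\zeta^n$ on the unit disc. The vector $\kappa^s_z=(b_nz^n)_n$ is then the function $(1-z\zeta)^{-2s}$. Define
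$$
Eg(\zeta)=g(-\zeta),\qquad C_d^sg(\zeta)=((\zeta+d)^2)^{-s}g(1/(\zeta+d)).
$$
The binomial theorem shows that $C_d^s$ has matrix entries
$$
(C_d^s)_{mn}\ =\ (-1)^m\,|d|^{-2s}d^{-m-n}\binom{m+n}m\frac{b_{m+n}^2}{b_mb_n}.
$$
So $C_d^s$ is compact and continuous in $s$, and its adjoint is $C_{-d}^s$. Let $\Pi$ be the projection onto the zeroth coordinate. Uniformly for $1/4\le s\le2$, we have
\begin{equation}\label{eq:C}
C_d^s=|d|^{-2s}\big(\Pi+O(1/|d|)\big),\qquad
C_d^s\kappa^s_z=((z-d)^2)^{-s}\kappa^s_{1/(z-d)} .
\end{equation}
On $\bC^{2k}\otimes\ell^2\otimes V$ we now have $\cL_{s,\rho_p}=A_sJ$, where
$$
(A_sg)_j=\sum_{l\ne j}\big(C_d^s\otimes\rho_p(N^{-d})\big)g_l,\qquad(Jg)_j=(E\otimes\rho_p(S))g_{\bar j}.
$$
A fixed vector of $A_sJ$ is holomorphic near the closed discs. So if $J-A_s$ is not invertible, then $\det(1-\cL_{s,\rho_p})=0$.

The scalar model acts on $\bC^{2k}\otimes\ell^2$. With $\chi(d)=e^{-\pi i\sgn(d)/4}$, it is
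$$
(A^0_sg)_j=\sum_{l\ne j}\chi(d)\,C_d^{s+1/4}g_l,\qquad(J^0g)_j=Eg_{\bar j}.
$$
The operators $A_s,A_s^0$ are compact and self-adjoint, and $J,J^0$ are self-adjoint and unitary.

\begin{lem}\label{lem:bounds}
For $w$ large, and all $k$, $p$ and $s\in[\sigma,1]$, we have
$$
A_s\ge-\tfrac12,\qquad-\tfrac1{100}\le A_s^0\le2,\qquad\|A_1\|<1,\qquad\|A_1^0\|<1.
$$
\end{lem}
\begin{proof}
The error terms in \eqref{eq:C} contribute $O(w^{-3/2})$ in norm. After conjugating $A_s$ by the diagonal operator with entries $\rho_p(N^{wj})$, it remains to consider the Toeplitz matrices with zero diagonal and entries $|d|^{-2s}$, respectively $\chi(d)|d|^{-2s-1/2}$.

For $a>0$, the sequence $2,1,2^{-a},3^{-a},\dots$ is convex and tends to zero, so it is positive definite by P\'olya's criterion. Thus the matrix with entries $|d|^{-a}$ is at least $-2w^{-a}$. This gives lower bounds for the first matrix and for the real part of the second. The imaginary part of the second has norm $O(1/w)$, because $\sum n^{-a}\sin nx$ is bounded uniformly in $x$ and $a\ge1$. Its real part has norm at most
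$$
\alpha\ :=\ \sqrt2\sum_{n\ge1}(wn)^{-2\sigma-1/2},
$$
which tends to $3\sqrt2/4=1.06\ldots$ as $w\to\infty$. The bounds at $s=1$ are clear.
\end{proof}

The next lemma is a form of the Birman--Schwinger principle. For a similar link between positivity and real resonances, see \cite{GQ10}.

\begin{lem}\label{lem:pos}
Let $J$ be self-adjoint and unitary. Let $A(t)\ge-1/2$, $0\le t\le1$, be a norm-continuous path of self-adjoint operators with $\|A(0)\|<1$. If every $J-A(t)$ is invertible, then $M=J-A(1)$ satisfies
$$
\ip{Mx}{x}\ \ge\ -2\|Mx\|^2\qquad\text{for all }x.
$$
\end{lem}
\begin{proof}
Extending the path linearly, we may assume that $A(0)=0$. Put $K=(J+\frac12)^{-1}$ and $B=(A(t)+\frac12)^{1/2}$, so that $J-A(t)=K^{-1}-B^2$. Then $1-BKB$ is self-adjoint and invertible for every $t$. At $t=0$ it equals $1-K/2>0$, so it is positive throughout. Hence, at $t=1$,
$$
M^{-1}\ =\ K+KB(1-BKB)^{-1}BK\ \ge\ K\ \ge\ -2 .
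$$
Apply this to the vector $Mx$.
\end{proof}

\begin{lem}\label{lem:eig}
For every $\lambda>1$ close enough to $1$, there are an $s\in[\sigma,1]$ and a unit vector $x$ with $J^0A^0_sx=\lambda x$ and $\ip{J^0x}x\ge1/3$.
\end{lem}
\begin{proof}
Suppose first that $J^0A_s^0x=\lambda x$, where $\|x\|=1$ and $\lambda\in\bC$, $|\lambda|\ge1$. Since $(2-A_s^0)(A_s^0+\frac1{100})\ge0$ and $\|A^0_sx\|=|\lambda|$, we get
$$
\lambda\ip{J^0x}x\ =\ \ip{A_s^0x}x\ \ge\ \tfrac12\big(|\lambda|^2-\tfrac1{50}\big).
$$
So $\lambda$ is real, and $\ip{J^0x}x\ge1/3$ if $\lambda\ge1$.

Let $r(s)$ be the largest real part of a point in the spectrum of $J^0A_s^0$. This is continuous, as the operators are compact, and $r(1)<1$. It therefore suffices to show that $r(\sigma)>1$.

Let $y=(2k)^{-1/2}(1,\dots,1)\otimes(1,0,0,\dots)$. Then $J^0y=y$. For $k$ large in terms of $w$, we also have $\|A_\sigma^0y-\alpha y\|\ll w^{-3/2}$, because $\sum_{d\in w\Z\setminus\{0\}}\chi(d)|d|^{-2\sigma-1/2}$ converges absolutely to $\alpha$. So for $M=J^0-0.99A_\sigma^0$ and $w$ large, $\|My+y/20\|<1/100$. This violates the conclusion of Lemma \ref{lem:pos}. Hence $J^0-tA^0_\sigma$ fails to be invertible for some $t\in(0,0.99]$, and $r(\sigma)\ge1/t>1$.
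\end{proof}

We now compare the two models. Let $\cD$ be the space of finite formal linear combinations of symbols $[l,z]$, where $1\le l\le2k$, $\Im(z)>0$ and $|z|<1/2$. Define
$$
P[l,z]\ =\ \sum_{j\ne l}\chi(d)\,((z-d)^2)^{-s-1/4}\,\Big[\bar j,\frac{-1}{z-d}\Big].
$$
Let $\iota_0,\iota_p,\iota_\infty$ be the linear maps that send $[l,z]$ to the vector supported at the index $l$, with value
$$
\kappa_z^{s+1/4},\qquad\kappa_z^s\otimes\Theta_z,\qquad\kappa_z^s\otimes e_z,
$$
respectively. Note that $d$ is even and that $(-i(z-d))^{-1/2}=\chi(d)((z-d)^2)^{-1/4}$. So \eqref{eq:theta} and \eqref{eq:C} give
\begin{equation}\label{eq:inter}
\iota_0P=J^0A_s^0\,\iota_0,\qquad\iota_pP=JA_s\,\iota_p .
\end{equation}
Since $\ip{E\kappa^s_z}{\kappa^s_{z'}}=(1+z\bar z')^{-2s}$, it follows from \eqref{eq:lim} that, for $u,u'\in\cD$ and $p\to\infty$,
\begin{equation}\label{eq:conv}
\|\iota_pu\|\to\|\iota_\infty u\|,\qquad\ip{J\iota_pu}{\iota_pu'}\to\ip{J^0\iota_0u}{\iota_0u'}.
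\end{equation}
The two limiting norms are related by an inequality of Lasota--Yorke type.

\begin{lem}\label{lem:LY}
There is a $C=C(w,k)$ such that, for all $s\in[\sigma,1]$ and $u\in\cD$,
$$
\|\iota_\infty Pu\|^2\ \le\ \tfrac45\|\iota_\infty u\|^2+C\|\iota_0u\|^2 .
$$
\end{lem}
\begin{proof}
Let $u_l$ be the part of $u$ with index $l$, and put $Y_{j}[l,z]=C_d^s\kappa_z^s\otimes e_{z-d}$. As $E$ and the Fourier transform are unitary,
$$
\|\iota_\infty Pu\|^2\ =\ \sum_j\sum_{l,l'\ne j}\ip{Y_ju_l}{Y_ju_{l'}}.
$$
Multiplication by $e^{-\pi idt^2}$ is unitary, so $\|Y_ju_l\|\le\|C_d^s\|\,\|\iota_\infty u_l\|$. By \eqref{eq:C}, the terms with $l=l'$ total at most $\|\iota_\infty u\|^2$ times
$$
(2+O(1/w))\sum_{n\ge1}(wn)^{-4\sigma},
$$
which tends to $3/4$ as $w\to\infty$.

For $l\ne l'$, put $d'=w(j-l')$. Then $\ip{Y_j[l,z]}{Y_j[l',z']}$ equals
$$
\Big(\big((z-d)(\bar z'-d')-1\big)^2\Big)^{-s}\big(-i(z-\bar z'-d+d')\big)^{-1/2}.
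$$
Since $|d|$, $|d'|$ and $|d-d'|$ are at least $w$, this is a bounded holomorphic function of $(z,\bar z')$ on the bidisc of radius $2$. Its coefficient of $z^m\bar z'^n$ is therefore $O(2^{-m-n})$. If $u_l=\sum c_z[l,z]$, then each moment $\sum c_zz^m$ has size at most $\|\iota_0u\|$, because $b_m(s+1/4)\ge1$. So each term with $l\ne l'$ is $O(\|\iota_0u\|^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
For large $p$, the group $\Gamma$ surjects onto $\SL_2(\F_p)$ \cite{MVW84}. By \eqref{eq:zeta}, it suffices to show that $J-A_s$ fails to be invertible for some $s\in[\sigma,1]$.

Suppose instead that, for infinitely many $p$, it is invertible on this whole interval. Apply Lemma \ref{lem:pos} to the path from $A_1$ to $A_s$ and to the vector $\iota_pu$. By \eqref{eq:inter}, we have $(J-A_s)\iota_pu=J\iota_p(u-Pu)$. Letting $p\to\infty$ and using \eqref{eq:conv}, we get
\begin{equation}\label{eq:key}
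\ip{J^0\iota_0(u-Pu)}{\iota_0u}\ \ge\ -2\|\iota_\infty(u-Pu)\|^2
\end{equation}
for all $s\in[\sigma,1]$ and $u\in\cD$.

Take $\lambda,s,x$ from Lemma \ref{lem:eig}. Let $W$ be the spectral subspace of the compact operator $J^0A_s^0$ for the open disc of radius $1/2$. It is closed and has finite codimension. The space $\iota_0\cD$ is dense, since a power series vanishing on an open set is zero. So there is a $u_0\in\cD$ with $\iota_0u_0-x\in W$. Put
$$
u_n=\lambda^{-n}P^nu_0,\qquad v_n=u_{n+1}-u_n .
$$
Then $\iota_0u_n\to x$ and $\iota_0v_n\to0$. Both sequences are orbits of $P/\lambda$, so Lemma \ref{lem:LY} gives
$$
\limsup\|\iota_\infty u_n\|^2\le5C,\qquad\|\iota_\infty v_n\|\to0.
$$
Now $u_n-Pu_n=(1-\lambda)u_n-\lambda v_n$. Inserting $u_n$ into \eqref{eq:key} and letting $n\to\infty$, we find that
$$
\tfrac13(\lambda-1)\ \le\ (\lambda-1)\ip{J^0x}x\ \le\ 10\,C(\lambda-1)^2 .
$$
As $C$ does not depend on $s$, this is false for $\lambda$ close to $1$.
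\end{proof}

\subsection{Modifications for Semigroups}

It remains to prove Theorem \ref{thm:2}. Let $D$ be the disc $|z-1|<3/2$ and let $I=[0,1]$. Each $g_a$ maps $\overline D$ into $D$, and $I$ into $I$. The operator $\cL_{s,\rho}$ is compact, so we must exclude solutions of $\cL_{s,\rho}f=f\ne0$ with $\Re(s)\ge\sigma$.

The semigroup $\Gamma_\cA$ is free. If $\g\in\Gamma_\cA$ has bottom row $(c,d)$, then $\|\g\|\asymp d$, and
$$
\g'(z)=d^{-2}(1+y_\g z)^{-2},\qquad y_\g=c/d\in[0,1].
$$
Thus \eqref{eq:iter} holds, with a set $Z(\tau)$ of elements having $d\asymp\tau^{-1/2}$, and again $\Re(s)\le\delta$. The proof of Lemma \ref{lem:low} applies unchanged, with the exponent of Corollary \ref{cor:adm}. So it suffices to bound $t=\Im(s)$ independently of $\rho$. For this we use only that $\sigma>1/2$.

An element $\g\in Z(\tau)$ is determined by either of the reduced fractions $y_\g$ and $\g(0)$, both of denominator $d$. Hence the $y_\g$ are spaced $\gg\tau$ apart, and the intervals $\g I$ have bounded overlap. Write $\|\cdot\|_2$ for the norm of $L^2(I,dx)$. Differentiating \eqref{eq:iter} and applying Cauchy--Schwarz gives
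$$
\|f'\|_2\ \le\ C_\tau|s|\,\|f\|_2+C\tau^{\sigma+(1-\delta)/2}\|f'\|_2 .
$$
Taking $\tau$ to be a small constant, we get $\|f'\|_2\ll|t|\,\|f\|_2$ for $|t|\ge1$.

Now let $|t|$ be large and $\tau=1/|t|$. Write \eqref{eq:iter} as $f=\sum(\g')^{it}h_\g$, where $h_\g=(\g')^{\Re(s)}\rho(\g)^{-1}f\circ\g$. Then
$$
\sum_\g\|h_\g\|_{H^1(I)}^2\ \ll\ \tau^{2\sigma-1}\big(\|f\|_2^2+\tau^2\|f'\|_2^2\big)\ \ll\ \tau^{2\sigma-1}\|f\|_2^2 .
$$
The function $\log(\g'/\tg')$ has derivative $2(y_{\tg}-y_\g)/((1+y_\g x)(1+y_{\tg}x))$. One integration by parts therefore gives
$$
\int_I(\g'/\tg')^{it}\ip{h_\g}{h_{\tg}}\,dx\ \ll\ \frac{\|h_\g\|_{H^1}\|h_{\tg}\|_{H^1}}{1+|t|\,|y_\g-y_{\tg}|}.
$$
Summing over pairs and using the spacing of the $y_\g$, we conclude that
$$
\|f\|_2^2\ \ll\ |t|^{1-2\sigma}\log|t|\ \|f\|_2^2 .
$$
So $t$ is bounded, and Theorem \ref{thm:2} follows. \qed

\end{document}
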